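# Exponential continuity and a quasiconformal model for postcritical sets of neutral quadratic polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_\theta$ be the union of the postcritical set and the Siegel disk of $e^{2\pi i\theta}z+z^2$. We prove that the first $n$ partial quotients of $\theta$ determine $H_\theta$ up to a Hausdorff error that is exponentially small in $n$, with universal constants, and that this order is sharp. We also show that all these Siegel disks are Jordan domains, and that their boundary parametrizations are stable exactly at Herman numbers. Both results follow from an explicit model of $H_\theta$, valid for every irrational $\theta$ up to a uniformly quasiconformal map.

## 1. Introduction

Let $\theta=[a_1,a_2,\dots]\in(0,1)$ be irrational, with convergents $p_n/q_n$. Put
$$f=f_\theta:z\mapsto e^{2\pi i\theta}z+z^2,\qquad c=c_\theta=-e^{2\pi i\theta}/2,\qquad v_j=f^j(c).$$
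Let $\mathcal O_\theta=\overline{\{v_j:j\ge1\}}$. Let $\Delta_\theta$ be the Siegel disk, or $\{0\}$ if $\theta$ is not a Brjuno number, and set
$$H_\theta=\mathcal O_\theta\cup\Delta_\theta .$$
For Brjuno $\theta$, let $\psi_\theta:\mathbb D\to\Delta_\theta$ be the conformal map fixing $0$ with $r_\theta=\psi_\theta'(0)>0$. We write $d_H$ for Hausdorff distance.

### Previous results

Qu [Q] proved that $\theta\mapsto H_\theta$ is upper semicontinuous on the irrationals. This extended results of Buff–Chéritat [BC] and Cheraghi [C1] for rotation numbers of high type.

The best known result is due to Dudko and Lyubich [DL1, DL2]; see the summary in [L, §2]. The set $H_\theta$ is their Mother Hedgehog, and its boundary is $\mathcal O_\theta$. It depends continuously on $\theta$, even uniformly for the compactification that allows $a_i=\infty$. This statement gives no rate. Dudko, Lim and Lyubich [DLL] also construct quasiconformal equivalences between renormalization towers with equal combinatorics.

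The Siegel disk is known to be a Jordan domain for $\theta$ of bounded type [D], for almost every $\theta$ [PZ], and for Brjuno $\theta$ of high type [SY, C3]. Its boundary contains $c$ when $\theta$ is a Herman number [H, Y], and the converse is known for high type [SY, C3]. The general statements are part of Conjecture III in [DLZ]. Lim [L, §1.4.2] has announced a proof for quadratic polynomials using perturbed Fatou coordinates; to my knowledge it has not yet appeared.

### New results

**Theorem A (rate of continuity).** There are universal constants $C>0$ and $0<\sigma<\rho<1$ such that, for all $n\ge1$ and all $a_1,\dots,a_n$,
$$\sigma^n\le\sup_{\alpha,\beta}d_H(H_\alpha,H_\beta)\le C\rho^n .$$
The supremum is over irrationals whose expansions begin with $a_1,\dots,a_n$.

Consequently, $\theta\mapsto H_\theta$ is pointwise Hölder continuous at an irrational $\alpha$ if and only if $\log q_n(\alpha)=O(n)$. This holds for almost every $\alpha$.

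In particular, the inclusion of $\mathcal O_\beta$ in the $\varepsilon$-neighbourhood of $\mathcal O_\alpha\cup\Delta_\alpha$ proved in [Q] holds as soon as $O(\log(1/\varepsilon))$ partial quotients agree, however large they are.

**Theorem B (parametrized continuity).** For every Brjuno number $\alpha$, the map $\psi_\alpha$ extends to a homeomorphism $\overline{\mathbb D}\to\overline{\Delta_\alpha}$. Moreover, the following are equivalent:

1. $\alpha$ is a Herman number.
2. $c_\alpha\in\partial\Delta_\alpha$, that is, $\mathcal O_\alpha=\partial\Delta_\alpha$.
3. Whenever Brjuno numbers $\alpha_k$ satisfy $\alpha_k\to\alpha$ and $r_{\alpha_k}\to r_\alpha$, we have $\psi_{\alpha_k}\to\psi_\alpha$ uniformly on $\overline{\mathbb D}$.

To define the model, put for $n\ge0$
$$b_n=\max\Big(1,\frac{q_{n+1}}{20q_n}\Big),\qquad \chi_n(w)=\frac{w}{\big(b_n-(b_n-1)w^{q_n}\big)^{1/q_n}},$$
$$\Psi_n=\chi_0\circ\dots\circ\chi_{n-1},\qquad X_\theta=\bigcap_n\Psi_n(\overline{\mathbb D}).$$

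**Theorem C (uniform model).** There is a universal $K$ such that, for every irrational $\theta$, some $K$-quasiconformal homeomorphism $\Phi=\Phi_\theta$ of $\mathbb C$ satisfies
$$\Phi(0)=0,\qquad\Phi(1)=c_\theta,\qquad\Phi(X_\theta)=H_\theta,\qquad\Phi(\partial X_\theta)=\mathcal O_\theta .$$
If $\theta$ is Brjuno, then $\Psi_n$ converges on $\mathbb D$ to a conformal map $\Psi_\infty$ onto $\operatorname{int}X_\theta$, and $\Phi\circ\Psi_\infty$ equals $\psi_\theta$ up to a rotation of $\mathbb D$.

We do not treat the finer topology of the hairs in the non-Herman case, or rates between expansions with different large entries.

### Input and conventions

Call $\theta$ *noble* if $a_i=1$ for all large $i$. For such $\theta$, the boundary $\partial\Delta_\theta$ is a quasicircle through $c$ [D]. Apart from classical results, we use only the following theorem.

**Uniform Bounds Theorem** (Dudko–Lyubich [DL1, Theorem 1.1]). *Let $\theta$ be of bounded type. Let $I\subset\partial\Delta_\theta$ be the combinatorially shorter arc between $z$ and $f^{q_n}(z)$, and let $3I$ be its union with the two adjacent arcs of the same combinatorial length. The family of curves in $\hat{\mathbb C}\setminus\Delta_\theta$ joining $I$ to $\partial\Delta_\theta\setminus3I$ has extremal width bounded by an absolute constant.*

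Section 2 adapts the Herman–Świątek cross-ratio argument [S] and Yoccoz's lemma on almost parabolic maps (see [dFdM]). Maps of the form $\chi_n$ describe the perturbed Siegel disks in [BC]. The idea of using a tower of explicit maps as a model comes from Chéritat's toy models and from Cheraghi [C2, C3].

Constants $C$, and those implicit in $\lesssim$, $\asymp$ and $O(1)$, are universal unless stated otherwise. Put $\ell_n=|q_{n-1}\theta-p_{n-1}|$, so that $\ell_0=q_0=1$. We use the standard facts
$$q_n\ell_n+q_{n-1}\ell_{n+1}=1,\quad \tfrac12\le q_n\ell_n\le1,\quad q_{n+2}\ge2q_n,\quad \ell_n\ge2\ell_{n+2},\quad\sum_{k\ge n}\frac1{q_k}\le\frac4{q_n}.$$
The set $\Lambda_n=\{-j\theta:0\le j<q_n\}+\mathbb Z$ has gaps of length between $\ell_n$ and $2\ell_n$. Its Hausdorff distance from $q_n^{-1}\mathbb Z$ is at most $\ell_{n+1}$.

## 2. Harmonic measure for noble rotation numbers

Let $\theta$ be noble. Let $\psi:\overline{\mathbb D}\to\overline{\Delta_\theta}$ be the linearizing map with $\psi(1)=c$. Let $\Pi$ be the $1$-periodic universal covering of $V=\mathbb C\setminus\overline{\Delta_\theta}$ by the lower half-plane, extended to $\mathbb R$ with $\Pi(0)=c$. Define an increasing homeomorphism $h$ of $\mathbb R$ by
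$$\Pi(h(x))=\psi(e^{2\pi ix}),\qquad h(0)=0 .$$
It commutes with $x\mapsto x+1$. Put
$$\mu(I)=|h(I)|,\qquad m_n(x)=\mu[x-\ell_n,x+\ell_n],\qquad s_n(x)=\frac{m_{n+1}(x)}{m_n(x)}.$$

**Proposition 2.1.**

(a) Two intervals of length $\ell_n$ within distance $L\ell_n$ of each other have comparable $\mu$-measure, with constants depending only on $L$.

(b) $s_n(x)\asymp\big(1+q_{n+1}\operatorname{dist}(x,q_n^{-1}\mathbb Z)\big)^{-2}$.

*Proof.* **Step 1: inverse branches.** The map $f:f^{-1}(V)\to V$ is a double covering, and the inclusion $f^{-1}(V)\subset V$ induces an isomorphism of fundamental groups. Hence $f^{-1}$ lifts to a univalent self-map $S$ of the lower half-plane with
$$f\circ\Pi\circ S=\Pi,\qquad S(u+2)=S(u)+1 .$$
Choose the lift whose boundary values satisfy $S(h(x+\theta))=h(x)$ for $0<x<1$. Put $u_0=h(\theta)$, and extend $S$ by reflection across $(u_0,u_0+1)$.

Suppose a holomorphic self-map $T$ of the half-plane is real and analytic on an interval. Its Nevanlinna representation gives there
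$$T'(u)=a+\int\frac{d\nu(t)}{(t-u)^2},\qquad a\ge0,\ \nu\ge0.$$
In particular $T'''\ge0$. For $S$ we have $a=1/2$, so for every interval $I$
$$\mu(I+\theta)\le2\mu(I).\tag{2.1}$$

For $u_1<u_2<u_3<u_4$, consider the cross-ratio
$$\frac{(u_2-u_1)(u_4-u_3)}{(u_3-u_1)(u_4-u_2)} .$$
Minus its logarithm is proportional to the hyperbolic length of $(u_2,u_3)$ in $(\mathbb C\setminus\mathbb R)\cup(u_1,u_4)$. By Schwarz–Pick, $S$ does not decrease cross-ratios of quadruples in $[u_0,u_0+1]$.

**Step 2: proof of (a).** Let $|I|=\ell_n$. If $\ell_n>1/8$, then $q_n<8$, and the intervals $I+j\theta$ with $0\le j<2q_n$ cover $\mathbb R/\mathbb Z$. So $\mu(I)\asymp1$ by (2.1).

Suppose $\ell_n\le1/8$, and let $J$ be the closed arc complementary to $3I$ in $\mathbb R/\mathbb Z$. The Uniform Bounds Theorem gives
$$\min(\mu(I),\mu(J))\lesssim\mu(I\pm\ell_n).$$
Since $\ell_n\le\operatorname{dist}(\theta,\mathbb Z)$, one of $I-\theta$ and $I-2\theta$ lies in $J$. Thus $\mu(J)\ge\mu(I)/4$ by (2.1). Adjacent intervals of length $\ell_n$ therefore have comparable measure, and (a) follows.

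From now on fix $n$ and write $s=s_n$.

**Step 3: transport.** We claim that
$$s(x+k\theta)\lesssim s(x)\qquad(0\le k\le q_n).\tag{2.2}$$
By (a), the cross-ratio of the $h$-image of $(x,\,x+\ell_{n+1},\,x+2\ell_n,\,x+3\ell_n)$ is comparable to $s(x)$. By Step 1, it does not increase when $x$ is replaced by $x+\theta$, provided $(x,x+3\ell_n)$ avoids $\mathbb Z$. This condition fails for at most four of the points $x+j\theta$, $0\le j<q_n$.

It therefore suffices to prove (2.2) for $k=1$ and all $x$. If $\ell_n\le1/8$, one of $(x,x+3\ell_n)$ and $(x-3\ell_n,x)$ avoids $\mathbb Z$, and we use the quadruple above or its mirror image. If $\ell_n>1/8$, we use $m_n\asymp1$ and (2.1).

**Step 4: the critical point.** We claim that
$$s(\theta)\lesssim s(0)^{3/2}.\tag{2.3}$$
On the lower half-plane put $S_+(u)=S(u)$ and $S_-(u)=S(u-1)$. Then $S_\pm(h(\theta\pm x))=h(\pm x)$ for $0<x<1$. Since $S$ is injective, the images under $S_+$ and $S_-$ of the lower half of $D(u_0,1/2)$ are disjoint.

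Put $D_\pm(t)=|S_\pm(u_0\pm t)|$. The reflected map $\pm S_\pm$ omits $(-\infty,0]$. Schwarz–Pick therefore shows that
$$|S_\pm(u_0\pm te^{i\varphi})|\asymp D_\pm(t)\qquad(t\le1/2,\ |\varphi|\le3\pi/4),$$
and that $D_\pm(t)\asymp D_\pm(t')$ when $t\asymp t'$ in $(0,1/2]$. The latter extends to $(0,1]$, because $D_\pm(1/2)\ge1/4$ by (2.1).

Take $r=m_{n+1}(\theta)/4$ and $R=m_n(\theta)/4\le1/2$. By (a),
$$D_\pm(r)\asymp m_{n+1}(0),\qquad D_\pm(R)\asymp m_n(0).$$
For each sign, consider the sector of $\{r<|u-u_0|<R\}$ of opening $3\pi/4$ that lies in the lower half-plane and is adjacent to $u_0\pm(r,R)$.

Put $A=\log(1/s(0))$. The maps $\log S_\pm$ send the two sectors to disjoint subsets of a rectangle of height $\pi$ and length $A+C$. The image of each radial segment has length at least $A-C$. If $A\le C$, then (2.3) is trivial. Otherwise the length–area inequality gives
$$\tfrac{3\pi}2(A-C)^2\le\pi(A+C)\log(R/r).$$
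Hence $\log(1/s(\theta))=\log(R/r)\ge\frac32(A-3C)$, which is (2.3).

By (a), (2.2) and (2.3),
$$s(0)\asymp s(q_n\theta)\lesssim s(\theta)\lesssim s(0)^{3/2}.$$
So $s(0)\asymp1$. Applying (2.2) again gives
$$s(x)\asymp1\qquad(x\in\Lambda_n).\tag{2.4}$$

**Step 5: proof of (b).** Let $(x,x')$ be a gap of $\Lambda_n$, and put $\eta=\ell_{n+1}$. If $\ell_n/\eta$ is below a fixed large constant, (b) follows from (a). Assume it is above that constant.

Composing $q_n$ integer translates of $S$ gives a self-map $T$ of the half-plane with
$$T(h(t+q_n\theta-p_n))=h(t)\qquad(x<t<x').$$
After a reflection if necessary, $T(h(t))=h(t+\eta)$ for $x-\eta<t<x'-\eta$. Rescale so that $h(x')-h(x)=1$. On $[h(x),h(x'-2\eta)]$ put $\phi(u)=T(u)-u$. By (a), $\phi(h(t))\asymp s(t)$.

The minimum $\epsilon=\phi(u_*)$ is positive and $O(\eta/\ell_n)$, hence small. By (2.4) and (a), $\phi(h(t))\asymp1$ when $t$ is within $3\eta$ of $x$ or $x'$. Thus $u_*=h(t_*)$ is at distance $\asymp1$ from both ends of the interval, and $\phi'(u_*)=0$.

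Since $\phi'''\ge0$, the function
$$\frac{\phi(u)-\epsilon}{(u-u_*)^2}=\int_0^1(1-\tau)\,\phi''\big(u_*+\tau(u-u_*)\big)\,d\tau$$
is nondecreasing. It is $\asymp1$ at both ends, so $\phi(u)\asymp\epsilon+(u-u_*)^2$ throughout.

By (a), the integral of $1/\phi$ over $[h(t),h(t+\eta)]$ is $\asymp1$. Hence, for $x\le t\le t_*$,
$$1+\frac{t-x}\eta\asymp1+\int_{h(x)}^{h(t)}\frac{du}{\phi(u)}\asymp\frac1{\sqrt\epsilon+u_*-h(t)}\asymp s(t)^{-1/2}.$$
Likewise $1+(x'-t)/\eta\asymp s(t)^{-1/2}$ for $t_*\le t\le x'$. Comparing the two at $t_*$ gives $t_*-x\asymp x'-t_*$. Therefore
$$s(t)\asymp\big(1+\operatorname{dist}(t,\Lambda_n)/\eta\big)^{-2},$$
which is equivalent to (b). ∎

## 3. The model and its welding

### 3.1. Elementary properties

In this subsection $\theta$ is any irrational. Put $U_n=\{|w|<e^{2/q_n}\}$, and abbreviate $q=q_n$, $b=b_n$. We have
$$\chi_n(w)^q=M(w^q),\qquad M(W)=\frac W{b-(b-1)W}.$$
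The Möbius map $M$ sends $\mathbb D$ onto the disk with diameter $(-\frac1{2b-1},1)$.

If $b>1$ and $w\in\overline{U_{n+1}}$, then $|w^q|\le e^{1/(10b)}$, and so
$$|1/M(w^q)|\ge be^{-1/(10b)}-(b-1)\ge9/10.\tag{3.1}$$
Thus $\chi_n$, the $q$-th root transform of $M$, is univalent near $\overline{U_{n+1}}$. It maps $U_{n+1}$ into $U_n$ and $\mathbb D$ into $\mathbb D$. If $b=1$, then $\chi_n$ is the identity and the same holds. In particular $\Psi_n:U_n\to U_0$ is univalent.

In the coordinate $w=e^{-\zeta}$, $\operatorname{Re}\zeta\ge0$, the map $\chi_n$ becomes
$$\hat\chi_n(\zeta)=\zeta+\frac1q\log P_n(\zeta),\qquad P_n(\zeta)=b-(b-1)e^{-q\zeta},\qquad\hat\chi_n'=\frac b{P_n}.$$
This map commutes with translation by $2\pi i/q$. Since $\operatorname{Re}P_n\ge1$, it is $b$-Lipschitz and changes imaginary parts by at most $\pi/(2q)$. Hence
$$\chi_n\circ\dots\circ\chi_N\ \text{ changes arguments by at most }2\pi/q_n\text{ on }\overline{\mathbb D}\setminus\{0\}.\tag{3.2}$$
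Also $b_k\le q_{k+1}/q_k$ and $b_kb_{k+1}\le q_{k+2}/(2q_k)$, so
$$b_m\cdots b_{n-1}\lesssim2^{-(n-m)/2}q_n/q_m.\tag{3.3}$$

By the binomial series, $\chi_n$ has nonnegative Taylor coefficients. Moreover $\chi_n(1)=1$ and $\chi_n'(1)=b_n$. Therefore $\Psi_n$ has nonnegative coefficients with sum $1$, the segment $[0,1]$ lies in $X_\theta$, and
$$|\Psi_n'|\lesssim2^{-n/2}q_n\quad\text{on }\overline{\mathbb D}.\tag{3.4}$$

For $0<r<1$ the sequence $\Psi_n(r)$ is nonincreasing. By Vitali's theorem, $\Psi_n$ converges locally uniformly on $\mathbb D$ to a map $\Psi_\infty$. Its derivative at $0$ is $\prod b_n^{-1/q_n}$, which is positive exactly when $\sum q_n^{-1}\log q_{n+1}<\infty$. So $\Psi_\infty$ is univalent if $\theta$ is Brjuno, and vanishes identically otherwise.

### 3.2. The exterior of the model

Let $\theta$ be noble, and choose $N$ with $\chi_k=\mathrm{id}$ for all $k\ge N$.

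For a given $n$, put $\tau=2-1/b_n$. The affine map $W\mapsto1+\tau(W-1)$ sends $M(\mathbb D)$ onto $\mathbb D$. Replace it by the map $1+re^{i\varphi}\mapsto1+t(r)e^{i\varphi}$, where $t(r)=\tau r$ for $r\le5/2$, $t(r)=r$ for $r\ge6$, and $t$ is affine in between. The new map is $7$-quasiconformal.

It lifts under $W=w^{q_n}$ to a homeomorphism
$$\lambda_n:\mathbb C\setminus\chi_n(\mathbb D)\to\mathbb C\setminus\mathbb D$$
that is the identity outside $U_n$ and fixes the $q_n$-th roots of unity. By (3.1), $\lambda_n$ is conformal on $\chi_n(U_{n+1}\setminus\overline{\mathbb D})$. If $b_n=1$, it is the identity.

Put $\gamma_n=\lambda_n\circ\chi_n$. This map preserves the unit circle and sends $U_{n+1}\setminus\overline{\mathbb D}$ conformally into $U_n\setminus\overline{\mathbb D}$.

We define homeomorphisms
$$\Theta_n:\mathbb C\setminus\chi_n\circ\dots\circ\chi_{N-1}(\mathbb D)\to\mathbb C\setminus\mathbb D,$$
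equal to the identity outside $U_n$, by downward induction. Start with $\Theta_N=\mathrm{id}$, and set
$$\Theta_n=\begin{cases}\gamma_n\circ\Theta_{n+1}\circ\chi_n^{-1}&\text{inside }\chi_n(U_{n+1}),\\ \lambda_n&\text{outside }\chi_n(U_{n+1}).\end{cases}$$
The two formulas agree on the separating analytic curve. In the first, $\Theta_{n+1}$ is composed only with conformal maps. So every $\Theta_n$ is $7$-quasiconformal, and
$$\Theta_0\circ\Psi_N=\gamma_0\circ\dots\circ\gamma_{N-1}\quad\text{on }\partial\mathbb D.\tag{3.5}$$

Lift $\gamma_n$ to $\mathbb R$ by $w=e^{2\pi ix}$, so that it fixes $q_n^{-1}\mathbb Z$ pointwise. Put $E_n=\gamma_0\circ\dots\circ\gamma_{n-1}$ and $E=E_N$.

**Lemma 3.1.** The map $E\circ h^{-1}$ is quasisymmetric with a universal constant.

*Proof.* By reflection, $E_n$ is univalent on the strip $|\operatorname{Im}x|<1/(\pi q_n)$. By Koebe's theorem, it has bounded distortion on real intervals of length $O(1/q_n)$. The map $E_n^{-1}\circ E$ moves points by at most $\sum_{k\ge n}1/q_k\le4/q_n$. Put $\tilde m_n(x)=E_n'(x)/q_n$. Then, for intervals $Q$,
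$$|E(Q)|\asymp\tilde m_n(x)\qquad\text{if }x\in Q,\quad 10/q_n\le|Q|\le20/q_n.\tag{3.6}$$
Direct calculation gives
$$\gamma_n'(x)=\frac{2b_n-1}{1+4b_n(b_n-1)\sin^2(\pi q_nx)} .$$
Since $b_n\asymp q_{n+1}/q_n$, Proposition 2.1(b) yields
$$\frac{\tilde m_{n+1}(x)}{\tilde m_n(x)}\asymp\frac{q_n}{q_{n+1}}\gamma_n'(x)\asymp\frac{m_{n+1}(x)}{m_n(x)}.\tag{3.7}$$

Let $I,J$ be adjacent intervals with common endpoint $x$ and $\mu(I)=\mu(J)$. We must show $|E(I)|\asymp|E(J)|$. If $\mu(I)\ge1$, this follows from periodicity. Otherwise choose $n$ with
$$10/q_{n+1}<|I\cup J|\le10/q_n .$$
Then $\mu(I)=\mu(J)\gtrsim m_{n+1}(x)$.

Proposition 2.1(a) and $\ell_k\ge2\ell_{k+2}$ give $m_k(x)\ge(1+1/C)\,m_{k+2}(x)$ for all $k$. Hence there is a universal $p$ such that $|I|,|J|\ge10/q_{n+p}$.

Cut $I$ and $J$ into intervals $Q$ of length between $10/q_{n+p}$ and $20/q_{n+p}$. For $t\in Q$, use (3.6), then (3.7) $p$ times, and then bounded distortion and Proposition 2.1(a):
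$$\frac{|E(Q)|}{\mu(Q)}\asymp\frac{\tilde m_{n+p}(t)}{m_{n+p}(t)}\asymp\frac{\tilde m_n(t)}{m_n(t)}\asymp\frac{\tilde m_n(x)}{m_n(x)} .$$
Summing over $Q$ proves the lemma. ∎

The Beurling–Ahlfors extension of $h\circ E^{-1}$ commutes with integer translations. Through $\Pi$ it induces a uniformly quasiconformal map $\Xi:\mathbb C\setminus\mathbb D\to\mathbb C\setminus\Delta_\theta$ with $\Xi(e^{2\pi iE(x)})=\psi(e^{2\pi ix})$. Define
$$\Phi=\psi\circ\Psi_N^{-1}\ \text{ on }\Psi_N(\overline{\mathbb D}),\qquad\Phi=\Xi\circ\Theta_0\ \text{ elsewhere}.$$
By (3.5), the definitions agree on the analytic curve $\Psi_N(\partial\mathbb D)$. So $\Phi$ is $K$-quasiconformal with $K$ universal. This proves Theorem C for noble $\theta$.

## 4. Proof of Theorem C

Put $G_n=\Phi\circ\Psi_n$. For $z\in G_n(\overline{\mathbb D})\setminus\{0\}$, define $\zeta_n(z)\in\mathbb C/2\pi i\mathbb Z$ by $z=G_n(e^{-\zeta_n(z)})$.

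**Lemma 4.1.** Let $\theta$ be noble, $z\in H_\theta\setminus\{0\}$ and $j\ge0$. Then, in the flat metric of $\mathbb C/2\pi i\mathbb Z$,
$$\big|\zeta_n(f^jz)-\zeta_n(z)+2\pi ijp_n/q_n\big|\le8\pi j/q_n^2 .$$

*Proof.* Let $e_n$ be $q_n$ times the left side. For large $N$ we have $G_N=\psi$, so $e_N\le2\pi j\ell_{N+1}\le2\pi j/q_N$.

Next, $\zeta_k=\hat\chi_k\circ\zeta_{k+1}$, where $\hat\chi_k$ is $b_k$-Lipschitz and commutes with translation by $2\pi i/q_k$. Since $|p_k/q_k-p_{k+1}/q_{k+1}|=1/(q_kq_{k+1})$,
$$e_k\le q_kb_k\Big(\frac{e_{k+1}}{q_{k+1}}+\frac{2\pi j}{q_kq_{k+1}}\Big)\le e_{k+1}+\frac{2\pi j}{q_k}.$$
Summing over $k\ge n$ gives $e_n\le8\pi j/q_n$. ∎

Now let $\theta$ be any irrational, and put $\theta_N=[a_1,\dots,a_N,1,1,\dots]$. The maps $\chi_k$ of $\theta_N$ equal those of $\theta$ for $k<N$, and are the identity for $k\ge N$. The maps $\Phi_{\theta_N}$ fix $0$ and satisfy $|\Phi_{\theta_N}(1)|=1/2$. A subsequence therefore converges to a $K$-quasiconformal map $\Phi$ with $\Phi(0)=0$ and $\Phi(1)=c_\theta$.

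Again put $G_n=\Phi\circ\Psi_n$, and let $Y=\Phi(X_\theta)$. For $w\in X_\theta$, the point $\Phi_{\theta_N}(w)$ lies in the invariant set $H_{\theta_N}=\Phi_{\theta_N}\Psi_N(\overline{\mathbb D})$. Passing to the limit, we obtain $f(Y)\subset Y$. Lemma 4.1 gives in the limit
$$\big|G_n^{-1}(f^jz)-e^{2\pi ijp_n/q_n}G_n^{-1}(z)\big|\le8\pi j/q_n^2\qquad(z\in Y).\tag{4.1}$$

Put $\rho_0=2^{-1/(2K)}$. By (3.4) and the Hölder continuity of $\Phi$, the map $G_n$ sends subsets of $\overline{\mathbb D}$ of diameter $O(1/q_n)$ to sets of diameter $O(\rho_0^n)$. Applying (4.1) to $c=G_n(1)$ gives
$$|G_n(w)-v_j|\lesssim\rho_0^n\quad\text{if }|w|=1,\ \ 1\le j\le q_n,\ \ |w-e^{2\pi ijp_n/q_n}|\le\pi/q_n.\tag{4.2}$$
Every $w\in\partial\mathbb D$ satisfies this condition for some $j$. Applying (4.1) to the arc $G_n([0,1])=\Phi([0,1])\subset Y$, with $1\le j\le q_n$, gives
$$d_H\big(G_n(\overline{\mathbb D}),Y\big)\lesssim\rho_0^n.\tag{4.3}$$

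The set $Y$ is the decreasing intersection of the disks $G_n(\overline{\mathbb D})$. Each point of $\partial Y$ is therefore a limit of points on their boundaries. By (4.2) and invariance,
$$\partial Y\subset\mathcal O_\theta\subset Y.\tag{4.4}$$

We next show that every $w\ne0$ in $\operatorname{int}X_\theta$ lies in $\Psi_\infty(\mathbb D)$. On a small disk about $w$, a subsequence of the maps $\Psi_n^{-1}$ converges to a holomorphic map $\omega$. By the Schwarz lemma, $\omega$ does not vanish.

Suppose $\omega$ were constant. By (3.2), the harmonic function $\arg\Psi_n^{-1}$ would have oscillation $O(1/q_n)$ on the disk. Then $q_n|(\Psi_n^{-1})'(w)|$ would be bounded, contradicting (3.4). So $\omega$ is nonconstant. Hence $|\omega(w)|<1$ and $w=\Psi_\infty(\omega(w))$.

If $\theta$ is not Brjuno, it follows that $Y$ has empty interior. Then (4.4) gives $Y=\mathcal O_\theta=H_\theta$.

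If $\theta$ is Brjuno, it follows that $\operatorname{int}X_\theta=\Psi_\infty(\mathbb D)$. The map $\Phi\circ\Psi_\infty$ is a locally uniform limit of the linearizing maps $\Phi_{\theta_N}\circ\Psi_N$. So it is holomorphic and conjugates the rotation to $f_\theta$, and $\operatorname{int}Y\subset\Delta_\theta$. Classically $\mathcal O_\theta$ lies in the Julia set, so $\partial Y$ avoids $\Delta_\theta$ by (4.4). Hence $\operatorname{int}Y=\Delta_\theta$ and $\partial Y=\mathcal O_\theta$. ∎

## 5. Proof of Theorem A

By (4.2) and (4.3), the points $v_1,\dots,v_{q_n}$ determine $H_\theta$ up to an error $O(\rho_0^n)$. We need to bound their speed in $\theta$. The bound must contain only the second power of the denominators, since a continued fraction interval of depth $n$ has length about $q_n^{-2}$.

### 5.1. Local scales

In this subsection $\theta$ is noble. Then $H=H_\theta$ is a closed Jordan disk and $f|H$ is a homeomorphism. On $G_n(\overline{\mathbb D})\setminus\{0\}$ define
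$$d_n(z,z')=q_n|\zeta_n(z)-\zeta_n(z')|,\qquad g_{n,z}(u)=G_n\big(e^{-\zeta_n(z)-u/q_n}\big),\qquad\delta_n(z)=\operatorname{diam}g_{n,z}(\mathbb D).$$

The map $g_{n,z}$ is a $K$-quasiconformal embedding of $D(0,2)$. It is therefore uniformly quasisymmetric on $\overline{\mathbb D}$, with power-type control [AIM, Chapter 3]. In particular:

- $|z-z'|\asymp\delta_n(z)$ if $1/C\le d_n(z,z')\le1$;
- $|z-z'|\lesssim\delta_n(z)\asymp\delta_n(z')$ if $d_n(z,z')\le8$.

Also $\delta_n(z)\lesssim1$, and $\delta_0(z)\asymp|z|$ because $\Phi$ is quasisymmetric. Lemma 4.1 gives
$$|d_n(f^kz,f^kz')-d_n(z,z')|\le16\pi k/q_n\qquad(z,z'\in H\setminus\{0\}).\tag{5.1}$$

**Lemma 5.1.** Let $z\in H\setminus\{0\}$, $k\ge0$ and $\epsilon\in\{\frac1{100},\frac12\}$. Assume:

(i) $d_n(f^kz,v_j)\ge2\epsilon$ for $1\le j\le k$;

(ii) if $z'\in H\setminus\{0\}$ and $d_n(f^kz,f^kz')=\epsilon$, then $10^{-3}\le d_n(z,z')\le1$.

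Then $|(f^k)'(z)|\asymp\delta_n(f^kz)/\delta_n(z)$.

*Proof.* By (i), the simply connected domain $D=g_{n,f^kz}(D(0,2\epsilon))$ contains no critical value of $f^k$. Let $T$ be the inverse branch on $D$ with $T(f^kz)=z$.

Follow an arc in $H$ from $f^kz$ towards $0$, and stop at the first point $y$ with $d_n(f^kz,y)=\epsilon$. By uniqueness of lifts, $T=(f|H)^{-k}$ on this arc. So (ii) applies to $z'=T(y)$.

The hyperbolic distance from $f^kz$ to $y$ in $D$ is bounded in terms of $K$. Koebe's theorem gives
$$|T'(f^kz)|\asymp\frac{|z'-z|}{|y-f^kz|}\asymp\frac{\delta_n(z)}{\delta_n(f^kz)}.\qquad∎$$

**Lemma 5.2.** For $z\in H\setminus\{0\}$, put $\kappa=|P_n(\zeta_{n+1}(z))|\in[1,2b_n]$. Then $\delta_n(z)\lesssim\kappa\,\delta_{n+1}(z)$. Consequently
$$\delta_n(z)\ge C^{-n-1}|z|/q_n,\qquad\delta_n(c)\ge C^{-n-1}.\tag{5.2}$$

*Proof.* The bounds (5.2) follow from the first assertion by induction, since $b_n\le q_{n+1}/q_n$ and $\kappa=1$ at $c$.

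If $b_n=1$, then $G_{n+1}=G_n$ and $q_{n+1}\le20q_n$, so the first assertion is clear. Assume $b_n>1$, so that $q_{n+1}=20q_nb_n$.

Let $D_*$ be the closed disk of radius $\kappa/q_{n+1}\le1/(10q_n)$ about $\zeta=\zeta_{n+1}(z)$. On $D_*$, and on the right half-plane,
$$|P_n'|\le e^{1/10}q_nb_n\le q_{n+1}/18 .$$
So $|P_n/P_n(\zeta)-1|\le1/18$ on $D_*$. Thus $\hat\chi_n$ extends to $D_*$, and $|\hat\chi_n'/\hat\chi_n'(\zeta)-1|\le1/17$ there. It follows that
$$\frac{d_{n+1}}{25\kappa}\le d_n\le\frac{d_{n+1}}{16\kappa}\qquad\text{on the ball }\mathcal B=\{z':d_{n+1}(z,z')\le\kappa\}.\tag{5.3}$$

The image $\hat\chi_n(D_*)$ contains the disk of radius $1/(25q_n)$ about $\zeta_n(z)$. The identity $\chi_n(w)^{q_n}=M(w^{q_n})$ shows that points of $D_*$ with negative real part are mapped outside $\chi_n(\overline{\mathbb D})$. Hence
$$z'\in H\setminus\{0\},\quad d_n(z,z')\le1/25\quad\Longrightarrow\quad z'\in\mathcal B.\tag{5.4}$$

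If $\kappa<1000$, apply (5.3) to $z$ and $z'=g_{n+1,z}(1)$. This gives $\delta_n(z)\asymp|z-z'|\asymp\delta_{n+1}(z)$.

Now assume $\kappa\ge1000$. Put $F=f^{q_n}$ and $m_0=\lfloor\kappa/1000\rfloor$, and let $0\le m\le m_0$. Lemma 4.1 at level $n+1$ has three consequences.

1. For all $z'\in H\setminus\{0\}$ we have $4m\le d_{n+1}(F^mz',z')\le8m$. This is because $q_np_{n+1}\equiv\pm1\pmod{q_{n+1}}$ and $q_{n+1}\ge20q_n$.
2. By (5.1), $F^m$ changes $d_{n+1}$-distances on $H\setminus\{0\}$ by at most $1/100$.
3. No critical value of $F^m$ lies in $\mathcal B$. Indeed, for $j\le mq_n$ the point $\zeta_{n+1}(v_j)$ is within $10\pi m/q_{n+1}$ of $-2\pi ijp_n/q_n$, where $P_n=1$. So $|P_n(\zeta_{n+1}(v_j))|\le1+2m<\kappa/2$.

These facts verify the hypotheses of Lemma 5.1 for $F^m$ at level $n+1$, with $\epsilon=1/2$.

They also verify them at level $n$, with $\epsilon=1/100$. We have $d_n(F^mz,z)\le1/2000$, so (i) follows from (5.4) and fact 3. For (ii), suppose $d_n(F^mz,F^mz')=1/100$. By (5.4), (5.3) and fact 2, $0.1\kappa\le d_{n+1}(z,z')\le0.3\kappa$. Then (5.3) gives (ii).

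Applying Lemma 5.1 at both levels, we obtain
$$\frac{\delta_{n+1}(F^mz)}{\delta_{n+1}(z)}\asymp|(F^m)'(z)|\asymp\frac{\delta_n(F^mz)}{\delta_n(z)}\asymp1 .$$
Finally, fact 1 and (5.3) give $1/C\le d_n(F^{m_0}z,z)\le1$. Hence
$$\delta_n(z)\asymp|F^{m_0}z-z|\le\sum_{m<m_0}|F^{m+1}z-F^mz|\lesssim\kappa\,\delta_{n+1}(z).\qquad∎$$

**Lemma 5.3.** At a noble $\theta$, for $1\le j\le q_n/400$,
$$|dv_j/d\theta|\le C^{n+1}q_n^2 .$$

*Proof.* Let $1\le l\le j$. Apply Lemma 5.1 with $z=v_l$, $k=j-l$ and $\epsilon=1/2$. Hypothesis (i) holds because Lemma 4.1 gives $d_n(v_j,v_{j'})\ge2\pi-16\pi/400$ for $1\le j'<j$. Hypothesis (ii) follows from (5.1). Together with (5.2), this gives
$$|(f^{j-l})'(v_l)|\,|v_l|\le C^{n+1}q_n .$$

The points $u_j=-e^{-2\pi i\theta}v_j$ satisfy $u_0=1/2$ and $u_{j+1}=e^{2\pi i\theta}u_j(1-u_j)$. Differentiating this recursion gives
$$\frac{du_j}{d\theta}=2\pi i\sum_{l=1}^j(f^{j-l})'(v_l)\,u_l .$$
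There are at most $q_n$ terms and $|u_l|=|v_l|\le2$, so the lemma follows. ∎

### 5.2. The upper bound

Suppose $\alpha$ and $\beta$ share $m$ partial quotients, and let $0\le n\le m-18$. Then $q_{n+18}\ge400q_n$, and
$$|\alpha-\beta|\le q_m^{-2}\le2^{n+19-m}q_{n+18}^{-2}.$$
Noble numbers are dense between $\alpha$ and $\beta$, and they have the same first $m$ partial quotients. Each $v_j$ is smooth in $\theta$. Lemma 5.3 at level $n+18$ therefore gives
$$|v_j(\alpha)-v_j(\beta)|\le C^{n+1}2^{-m}\qquad(1\le j\le q_n).$$

By (4.2), the parametrized Jordan curves $G_n^\alpha|\partial\mathbb D$ and $G_n^\beta|\partial\mathbb D$ are uniformly within
$$\varepsilon=C\rho_0^n+C^{n+1}2^{-m}$$
of each other. A point farther than $\varepsilon$ from one curve has the same winding number for both. So the closed disks they bound are within Hausdorff distance $\varepsilon$. By (4.3), $d_H(H_\alpha,H_\beta)\lesssim\varepsilon$.

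Take $n=\lfloor m/L\rfloor$ with $L$ a large universal constant. This gives $d_H(H_\alpha,H_\beta)\le C\rho^m$ with $\rho<1$ universal. Small $m$ are covered by $H_\theta\subset\overline{D(0,2)}$.

### 5.3. The lower bound

Fix $a_1,\dots,a_n$ and put $\alpha=[a_1,\dots,a_n,1,1,\dots]$. Let $N=Ln$, where $L$ is a large universal integer chosen below. Obtain $\beta$ from $\alpha$ by replacing the entry $a_{N+1}$ with a very large integer. Then
$$H_\alpha=G_n^\alpha(\overline{\mathbb D}),\qquad H_\beta=G_n^\beta(\chi_N(\overline{\mathbb D})),$$
where $\chi_N$ is the map belonging to $\beta$. Let $g_\alpha,g_\beta$ be the maps $g_{n,c}$ of the two parameters.

By (5.2) and quasisymmetry, there is a universal $C_1$ such that, with $r=C_1^{-n}$,
$$D(c_\theta,2r)\subset g_\theta(D(0,1/2))\qquad(\theta=\alpha,\beta).$$
Choose $u\in(0,1/2)$ so that $x=g_\alpha(u)$ satisfies $|x-c_\alpha|=r$. Since $g_\alpha(D(u,u))\subset H_\alpha$, we have $D(x,r/C)\subset H_\alpha$. For large $L$ we have $|c_\alpha-c_\beta|\le\pi q_N^{-2}<r$. So $x=g_\beta(u')$ with $|u'|<1/2$.

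Put $t=q_n/q_N$, so that $2^{-(N-n)}\le t\le2^{-(N-n-1)/2}$. Choose $u''$ with $|u''-u'|\le\pi t$ and $\operatorname{Im}(u''/t)\equiv\pi\pmod{2\pi}$.

On $D(u'',t)$, the real part of $e^{-u/t}$ is bounded above by a negative number independent of $a_{N+1}$. On $\chi_N(\overline{\mathbb D})$ we have $\operatorname{Re}w^{q_N}\ge-1/(2b_N-1)$. So if $a_{N+1}$ is large enough, $g_\beta(D(u'',t))$ is disjoint from $H_\beta$.

Let $y=g_\beta(u'')$. Quasisymmetry gives a universal $a>0$ with
$$|y-x|\lesssim t^a,\qquad\operatorname{dist}(y,H_\beta)\gtrsim t^{1/a}C^{-n-1}.$$
For $L$ large, the first inequality puts $y$ in $D(x,r/C)\subset H_\alpha$. The second then gives $d_H(H_\alpha,H_\beta)\ge\sigma^n$ with $\sigma>0$ universal.

### 5.4. The Hölder criterion

Suppose $d_H(H_\alpha,H_\beta)\le C_\alpha|\alpha-\beta|^\gamma$ for all irrational $\beta$ and some $\gamma>0$. The lower bound gives $\sigma^n\le2C_\alpha q_n^{-2\gamma}$. So $\log q_n=O(n)$.

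Conversely, suppose $\beta$ shares exactly $n$ initial entries with $\alpha$. Then a rational with denominator less than $q_{n+3}=q_{n+3}(\alpha)$ lies between them. The best approximation property gives
$$|\alpha-\beta|\ge\ell_{n+3}/q_{n+3}\ge1/(2q_{n+3}^2).$$
If $\log q_n=O(n)$, the upper bound $C\rho^n$ is therefore at most $C_\alpha|\alpha-\beta|^\gamma$ for some $\gamma>0$. The condition holds almost everywhere by the Khinchin–Lévy theorem. ∎

## 6. Proof of Theorem B

Let $\alpha$ be Brjuno.

### 6.1. The boundary is a Jordan curve

The Taylor coefficients of $\Psi_\infty$ are nonnegative and have sum at most $1$. So $\Psi_\infty$ extends continuously to $\overline{\mathbb D}$, with values in $X_\alpha$. Being univalent on $\mathbb D$, it does not vanish on $\partial\mathbb D$.

Let $|w|=1$. By (3.2) and continuity, the argument of $\Psi_n^{-1}(\Psi_\infty(w))$ is within $2\pi/q_n$ of $\arg w$ for every $n$. Thus $\Psi_\infty(w)$ determines $w$. So $\Psi_\infty$ is injective on $\overline{\mathbb D}$, and Theorem C gives the first assertion.

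Since $|\Psi_\infty(w)|\le\Psi_\infty(1)\le1$, we also obtain
$$c_\alpha\in\partial\Delta_\alpha\iff\Psi_\infty(1)=1.\tag{6.1}$$

### 6.2. Equivalence of (1) and (2)

We recall Yoccoz's description of Herman numbers [Y, §2.5]. Put $x_n=\ell_{n+1}/\ell_n$ and
$$B_n=\frac1{\ell_n}\sum_{k\ge n}\ell_k\log\frac1{x_k},\qquad R_n(y)=\begin{cases}e^y,&y\le\log(1/x_n),\\ x_n^{-1}\big(y-\log(1/x_n)+1\big),&y\ge\log(1/x_n).\end{cases}$$
A Brjuno number is Herman if and only if, for every $m$, there is $n\ge m$ with
$$R_{n-1}\circ\dots\circ R_m(0)\ge B_n .$$

On $[0,\infty)$ define the nondecreasing maps
$$k_n(y)=R_n^{-1}(\max(y,1)),\qquad\tilde k_n(y)=\hat\chi_n(\ell_{n+1}y)/\ell_n .$$
With $\nu_n=q_n\ell_n$, we have
$$\tilde k_n(y)=x_ny+\nu_n^{-1}\log\big(1+(b_n-1)(1-e^{-\nu_nx_ny})\big).$$
Here $b_n\asymp1/x_n$ and $0\le\nu_n^{-1}-1\le x_n$. So both $k_n(y)$ and $\tilde k_n(y)$ equal
$$x_ny+\log\big(1+\min(y,1/x_n)\big)+O(1).$$

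By (3.3), $\tilde k_m\circ\dots\circ\tilde k_{n-1}$ has Lipschitz constant $O(2^{-(n-m)/2})$. Replacing the factors one at a time and summing a geometric series gives
$$|\tilde k_m\circ\dots\circ\tilde k_{n-1}-k_m\circ\dots\circ k_{n-1}|\le C.\tag{6.2}$$
The same estimates on $b_k$ and $\nu_k$ show that $t_n=\sum_{k\ge n}q_k^{-1}\log b_k$ satisfies $t_n/\ell_n=B_n+O(1)$.

Put $y_m=-\log\Psi_m^{-1}(\Psi_\infty(1))\ge0$, so that $y_m=\hat\chi_m(y_{m+1})$. We claim that
$$y_m=\lim_{n\to\infty}\hat\chi_m\circ\dots\circ\hat\chi_{n-1}(t_n).\tag{6.3}$$
For real $y\ge0$ we have $\hat\chi_k(y)\le y+q_k^{-1}\log b_k$. So $y_n\le t_n$, and each term on the right of (6.3) is at least $y_m$. For fixed $y>0$ we eventually have $t_n<y$. So the upper limit of these terms is at most $-\log\Psi_m^{-1}(\Psi_\infty(e^{-y}))$. Letting $y\to0$ proves (6.3).

Since $k_n(B_{n+1})\le B_n$, the numbers $k_m\circ\dots\circ k_{n-1}(B_n)$ are nonincreasing in $n$. Call their limit $J_m$. By (6.2) and (6.3),
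$$|y_m/\ell_m-J_m|\le C .$$

Suppose $\alpha$ is Herman. Since $k_n\circ R_n=\mathrm{id}$ on $[0,\infty)$, every $J_m$ is $0$. So $y_m\lesssim\ell_m$, and (3.3) gives $y_0\lesssim2^{-m/2}$ for all $m$. Thus $y_0=0$, and (2) follows from (6.1).

Conversely, suppose (2) holds. Then all $y_m$ vanish, so all $J_m\le C$. Given $m$, take $m'>m+C+1$. Since $R_k(y)\ge y+1$ for $y\ge0$, we have for large $n$
$$R_{m'-1}\circ\dots\circ R_m(0)>C+1\ge k_{m'}\circ\dots\circ k_{n-1}(B_n).$$
Apply $R_{n-1}\circ\dots\circ R_{m'}$ and use $R_j(k_j(y))\ge y$. This gives $R_{n-1}\circ\dots\circ R_m(0)\ge B_n$. So $\alpha$ is Herman.

### 6.3. Equivalence of (2) and (3)

Assume (2), and let $\alpha_k$ be as in (3). It suffices to show that every subsequence has a further subsequence with the required convergence. So we may assume that $\Phi_{\alpha_k}\to\Phi_*$, that $\Psi_\infty^{\alpha_k}\to\Psi_*$ locally uniformly on $\mathbb D$, and that
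$$\Phi_{\alpha_k}(\Psi_\infty^{\alpha_k}(w))=\psi_{\alpha_k}(\omega_kw),\qquad|\omega_k|=1,\quad\omega_k\to\omega .$$

For fixed $n$ and large $k$, the numbers $\alpha_k$ and $\alpha$ have the same $\Psi_n$. So (4.3) and Theorem A give $\Phi_*(X_\alpha)=H_\alpha$.

The map $\Phi_*\circ\Psi_*$ linearizes $f_\alpha$ and has derivative $\omega r_\alpha$ at $0$. It therefore equals $w\mapsto\psi_\alpha(\omega w)$. Hence $\Psi_*$ maps $\mathbb D$ conformally onto $\operatorname{int}X_\alpha$, with $\Psi_*(0)=0$ and $\Psi_*'(0)>0$. Thus $\Psi_*=\Psi_\infty^\alpha$.

The coefficient sequences of $\Psi_\infty^{\alpha_k}$ are nonnegative, have sum at most $1$, and converge termwise. By (6.1), the limit sequence has sum exactly $1$. So the convergence holds in $\ell^1$, and $\Psi_\infty^{\alpha_k}\to\Psi_\infty^\alpha$ uniformly on $\overline{\mathbb D}$. Composing with $\Phi_{\alpha_k}$ proves (3).

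Conversely, assume (3). Take for $\alpha_k$ the subsequence of noble approximants used in Section 4. Their linearizing maps converge locally uniformly to $\Phi\circ\Psi_\infty$, so $r_{\alpha_k}\to r_\alpha$. Each curve $\partial\Delta_{\alpha_k}$ contains $c_{\alpha_k}$. Uniform convergence on $\overline{\mathbb D}$ then gives $c_\alpha\in\partial\Delta_\alpha$. ∎
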